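\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}\,}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathcal A}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Localization for Weak Potentials in Every Dimension]{Complete Anderson Localization for Arbitrarily Weak Quasi-Periodic and Random Potentials in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in every dimension $d$, ergodic potentials of arbitrarily small amplitude can localize the entire spectrum of a Schr\"odinger operator on $\ell^2(\Z^d)$, spectrally and dynamically, in classes where separation of variables is impossible.

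For every rationally independent frequency vector, Liouville or not, there are arbitrarily small continuous sampling functions on the circle that give exponential localization at all energies for all phases outside a set of Hausdorff dimension zero. For Diophantine frequencies, almost sure localization can be achieved with $C^\infty$ sampling functions. Arbitrarily small continuous sampling functions with almost sure localization exist over every free $\Z^d$-action on a finite-dimensional compact metric space.

We also construct arbitrarily weak stationary random potentials with a finite range of dependence that have no extended states. Thus the delocalization of the weakly disordered Anderson model in dimensions $d \ge 3$ does not follow from smallness, stationarity and independence at large distances.
\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

A bounded potential $V : \Z^d \to \R$ defines a self-adjoint operator $H = H^V$ in $\ell^2(\Z^d)$,
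\begin{equation}\label{e.oper}
[H\psi](n) = \sum_{i=1}^d \big( \psi(n+e_i) + \psi(n-e_i) \big) + V(n)\psi(n).
\end{equation}
We write $|n| = \max_i |n_i|$. We call $H$ \emph{completely localized} if it has pure point spectrum and there is $m > 0$ such that every eigenfunction is $O(e^{-m|n|})$ and
$$
\sup_{t \in \R} \big| \langle \delta_x , e^{-itH} \delta_y \rangle \big| \le C_y \, e^{-m|x|} \quad \text{for all } x,y \in \Z^d.
$$

In high dimensions, localization at all energies is ordinarily associated with large potentials. It holds for strong disorder \cite{AM93, DK89, FS83}, and there are large coupling theorems for quasi-periodic potentials \cite{B07, BGS02, C12, JLS20}. Weak independent disorder produces pure point spectrum for $d = 1$ \cite{KS80} and, by a recent preprint, for $d = 2$ \cite{O26b}. For $d \ge 3$ it localizes the edges of the spectrum \cite{A94}, but by \cite{O26a} an interval of absolutely continuous spectrum survives. One can always form a \emph{separable} potential $V(n) = \sum_i V_i(n_i)$ from small one-dimensional examples; compare \cite{CKMVT19, DFG19}. However, this requires exact correlations along infinite hyperplanes.

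The purpose of this paper is to show that neither large amplitude nor such long-range order is needed for complete localization, whatever the dimension.

\subsection{Quasi-Periodic Potentials}

Let $\T = \R/\Z$ and $\alpha_1, \ldots, \alpha_d \in \T^b$, and put $\alpha(n) = \sum_i n_i \alpha_i$. We assume that $\alpha(n) \ne 0$ for $n \ne 0$, and consider
\begin{equation}\label{e.qp}
V_\omega(n) = f(\omega + \alpha(n)), \qquad \omega \in \T^b.
\end{equation}
For $d = b = 1$, Damanik and Gorodetski \cite{DG16} obtained pure point spectrum for any irrational frequency and a suitable arbitrarily small continuous $f$. Their result concerns the orbit of one prescribed phase. As they point out, the main object of interest is the almost sure spectral type. We obtain almost sure localization, and we do so on every lattice $\Z^d$.

\begin{theorem}\label{t.main1}
For all $d, b \ge 1$, every $\alpha$ as above and every $\varepsilon > 0$, there is $f \in C(\T^b,\R)$ with $\|f\|_\infty < \varepsilon$ such that the operator with potential \eqref{e.qp} is completely localized for Lebesgue almost every $\omega$. If $b = 1$, one can arrange that the exceptional phases form a set of Hausdorff dimension zero.
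\end{theorem}

For $b = 1$ and $d \ge 2$, a look at Fourier coefficients shows that \eqref{e.qp} is separable only when $f$ is constant. So the theorem cannot be obtained by adding one-dimensional examples. There is also no conflict with Gordon-type theorems such as \cite{G17}, where the required quality of rational approximation depends on $f$.

We call $\alpha$ \emph{Diophantine} if $\dist(\alpha(n),0) \ge c|n|^{-\sigma}$ for some $c, \sigma > 0$ and all $n \ne 0$. For such frequencies the phenomenon is not caused by a lack of smoothness.

\begin{theorem}\label{t.main2}
If $\alpha$ is Diophantine, there is $\gamma > 0$ with the following property. For every $\varepsilon > 0$, there is $f \in C^\infty(\T^b,\R)$ with $\|f\|_{C^\gamma} < \varepsilon$ such that the operator with potential \eqref{e.qp} is completely localized for Lebesgue almost every $\omega$.
\end{theorem}

Localization at small coupling was known for the unbounded Maryland potential on $\Z^d$ \cite{FP84}, and on $\Z$ for sampling functions with a jump \cite{JK19, JLS26}. For $d \ge 2$, we know of no earlier example with a small continuous function on the circle.

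The torus plays no role in Theorem~\ref{t.main1}. Let $T$ be an action of $\Z^d$ by homeomorphisms of a compact metric space $\Omega$. It is \emph{free} if $T^n\omega \ne \omega$ for all $\omega$ and all $n \ne 0$. We call $F \in C(\Omega,\R)$ separable if $n \mapsto F(T^n\omega)$ is separable for every $\omega$. The main example is $F = 0$.

\begin{theorem}\label{t.main3}
Suppose that $\Omega$ has finite covering dimension, $T$ is free, $F \in C(\Omega,\R)$ is separable, and $\varepsilon > 0$. Then there are $f \in C(\Omega,\R)$ with $\|f - F\|_\infty < \varepsilon$ and a Borel set $\mathcal N \subset \Omega$, null for every invariant probability measure, such that the operator with potential $V_\omega(n) = f(T^n\omega)$ is completely localized for every $\omega \notin \mathcal N$.
\end{theorem}

\begin{remark}
For $d = 1$ every $F$ is separable, so almost sure complete localization is dense in $C(\Omega,\R)$. This covers all irrational rotations, minimal skew-shifts and aperiodic subshifts. In contrast, for a rotation the generic almost sure spectral type is singular continuous \cite{AD05, BD08}.
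\end{remark}

\subsection{Random Potentials}

A random potential has \emph{range of dependence} at most $\rho$ if its restrictions to any two sets at distance greater than $\rho$ are independent. For $d \ge 2$, a bounded stationary potential of this kind is separable only if it is constant.

\begin{theorem}\label{t.main4}
For every $d \ge 1$, there is $C$ such that for every $\varepsilon \in (0,\frac12)$, there is a stationary random potential $V$ on $\Z^d$ with the following properties.
\begin{enumerate}
\item $\|V\|_\infty < \varepsilon$, and the range of dependence is at most $\varepsilon^{-C}$.
\item $H^V$ is almost surely completely localized. The same is true of $H^{V+W}$ for each fixed $W : \Z^d \to \R$ with $\|W\|_\infty \le \varepsilon^C$.
\end{enumerate}
\end{theorem}

The potential is explicit; see \eqref{e.model}. Thus no theorem on extended states at weak disorder can hold for all finitely dependent potentials with a threshold that is independent of the range. Indeed, the threshold must decay at least like a power of the range.

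In all four theorems the shape of the potential depends on $\varepsilon$. We make no claim about $\lambda V$ for fixed $V$ and $\lambda \to 0$. For $d \ge 2$ we are also unable to treat general backgrounds, which is possible on $\Z$ \cite{AD26, DG16, KS80}. In particular, we leave the following open.

\begin{question}
For $d \ge 3$, are the potentials with pure point spectrum dense in $\ell^\infty(\Z^d,\R)$?
\end{question}

\subsection{Local Separation of Variables}

Our potentials are separable only approximately and locally. On each cube of a certain fixed size they are close to a sum of $d$ weak one-dimensional random potentials, and these summands change slowly as the cube moves. The operator estimate of Kunz and Souillard \cite{KS80}, in the quantitative form due to Simon \cite{S82}, gives each summand a barrier at every energy. Barriers force the $d$-dimensional Green function to decay on every non-resonant cube.

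The slow change necessarily makes eigenvalues of distant cubes cross, so resonances cannot be excluded. What can be excluded is that many cubes resonate at once. The probability of this is smaller than any power of the length scale, while the summands can be replaced completely over a polynomial distance. This is why the initial estimate is compatible with finite dependence, and with any free action.

The remaining scales are treated by a multiscale analysis in the tradition of \cite{DK89, FS83}. The use of ever finer random perturbations of a sampling function appears in the work of Chulaevsky \cite{C12} at large coupling, and in \cite{DG16}. To dispense with arithmetic conditions, we choose these perturbations by the method of conditional probabilities \cite{ES73}, on marker sets with small boundaries as in \cite{L95, Sz15}. The extension of the Kunz-Souillard method to correlated variables in \cite{DG16} is not used.

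Section~\ref{s.sep} contains the estimates for separable potentials, and Section~\ref{s.msa} the deterministic multiscale argument. Theorem~\ref{t.main4} is proved in Section~\ref{s.random}, and Theorems~\ref{t.main1}--\ref{t.main3} are proved in Section~\ref{s.qp}.

\section{A Kunz-Souillard Estimate for Separable Potentials}\label{s.sep}

A \emph{cube} is a set $\Lambda_r(x) = \{ n \in \Z^d : |n-x| \le r \}$, and $\Lambda_r = \Lambda_r(0)$. We write $H_\Lambda$ for the restriction of $H$ to $\Lambda$, and $G_\Lambda = (H_\Lambda - E)^{-1}$.

A random potential \emph{contains noise of size $a$} on $\Lambda$ if it has the form $v + \xi$ there, where the $\xi(n)$ are independent, uniformly distributed on $[-a,a]$, and independent of $v$. In estimates we condition on $v$. Wegner's estimate \cite{W81} then states that
\begin{equation}\label{e.wegner}
\PP \big( \dist(E,\sigma(H_\Lambda)) \le t \big) \le |\Lambda| \, t/a \qquad (E \in \R, \ t > 0).
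\end{equation}
Apply it to one cube, with $E$ running through the eigenvalues of another. If there is noise of size $a$ on $\Lambda_r$, we get
\begin{equation}\label{e.pairs}
\PP \big( \text{two disjoint cubes in $\Lambda_r$ have spectra within $t$} \big) \le (2r+1)^{4d+2} \, t/a.
\end{equation}

The next three lemmas concern $d = 1$. The first is the Kunz-Souillard estimate \cite{KS80, S82}, phrased for transfer matrices. We include its short proof.

\begin{lemma}\label{l.ks}
There is $c_0 \in (0,1)$ such that the following holds. If $V$ contains noise of size $a \le 1$ on an interval with $N \ge 2$ points, then the transfer matrix $A(E)$ across this interval obeys $\E \|A(E)\|^{-1} \le e^{-3c_0 a^2 N}$ for every $E \in \R$.
\end{lemma}

\begin{proof}
For $g = \left(\begin{smallmatrix} p & q \\ r & s \end{smallmatrix}\right) \in \mathrm{SL}(2,\R)$, define a unitary operator on $L^2(\R)$ by
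$$
(\Pi_g \phi)(x) = |rx+s|^{-1} \phi \Big( \frac{px+q}{rx+s} \Big).
$$
Then $\Pi_g \Pi_h = \Pi_{hg}$. The unit vector $\phi_0(x) = (\pi(1+x^2))^{-1/2}$ obeys $\Pi_g \phi_0 \ge \|g\|^{-1} \phi_0$ pointwise. Hence $\E \|A(E)\|^{-1} \le \| \E \Pi_{A(E)} \|$.

For $g = \left(\begin{smallmatrix} t & -1 \\ 1 & 0 \end{smallmatrix}\right)$ we have $\Pi_g = U S_t$, where $(U\phi)(x) = |x|^{-1}\phi(-1/x)$ and $S_t$ is translation by $t$. By independence, $\E \Pi_{A(E)}$ is a product of $N$ operators $U S_{E - v(n)} K$, where $K$ is the Fourier multiplier $\sin(ak)/(ak)$. Since $K$ is a contraction that commutes with translations, the product has norm at most $\|KUK\|^{\lfloor N/2 \rfloor}$.

Let $P$ project onto the frequencies $|k| \le 1/16$, and let $\chi$ be the indicator function of $[-1,1]$. The Hilbert-Schmidt norm of $\chi P$ is $(8\pi)^{-1/2} < 1/4$, and $U = U\chi + \chi U$. Thus $\|PUP\| \le 1/2$. Moreover, $\|K\phi\|^2 \le \|\phi\|^2 - \delta \|P^\perp \phi\|^2$, where $\delta$ is a positive absolute constant times $a^2$. Take $\|\phi\| = 1$ and $\psi = K\phi$. Then
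$$
\|\psi\| = \|U\psi\| \le \|P^\perp U\psi\| + \tfrac12 \|\psi\| + \|P^\perp \phi\|,
$$
and therefore
$$
\|KU\psi\|^2 \le 1 - \delta \|P^\perp \phi\|^2 - \delta \|P^\perp U\psi\|^2 \le 1 - \tfrac{\delta}{8} \|\psi\|^2 \le 1 - \tfrac{\delta}{8} \|KU\psi\|^2 .
$$
So $\|KUK\|^2 \le (1+\delta/8)^{-1}$, and the lemma follows.
\end{proof}

Define the \emph{barrier height} of a finite interval $J \subset \Z$ by
$$
\beta(J,E) = \max_{I \subset J} \, \log |\det (H_I - E)|.
$$
Here $I$ runs over the subintervals of $J$, and the empty interval contributes $0$.

\begin{lemma}\label{l.barrier}
Suppose that $|V| \le B$ and that $V$ contains noise of size $a \le 1$ on an interval $J$ with $N \ge 2$ points. Then
$$
\PP \Big( \inf_{E \in \R} \beta(J,E) < c_0 a^2 N \Big) \le C_B \, N e^{-c_0 a^2 N}.
$$
\end{lemma}

\begin{proof}
Put $Q = e^{c_0 a^2 N}$ and suppose that $\beta(J,E) < \log Q$. Then $|E| \le B+5$, since otherwise $|\det(H_J - E)| \ge 3^N$. The non-zero entries of transfer matrices are, up to sign, determinants of subintervals. So at energy $E$, all transfer matrices across subintervals of $J$ have norm at most $2Q$. Expanding $A(E')$ in powers of $E' - E$ gives
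$$
\|A(E')\| \le 2Q(1 + 2Q|E'-E|)^N \le 2eQ \quad \text{if } |E'-E| \le (2NQ)^{-1}.
$$
Thus $\|A(E')\| \le 2eQ$ at some point of a fixed net with $O_B(NQ)$ points. By Lemma~\ref{l.ks}, this has probability at most $2eQ^{-2}$ for each point.
\end{proof}

\begin{lemma}\label{l.green}
Let $x < y$ be points of a finite interval $J$, and let $E \in \R \setminus \sigma(H_J)$. Then
$$
|G_J(x,y)| \le \|G_J\|^2 e^{-\beta([x+1,y-1],E)}.
$$
\end{lemma}

\begin{proof}
Let $I$ attain the maximum defining $\beta([x+1,y-1],E)$. Let $M$ be the Schur complement of $H_I - E$ in $H_J - E$, so that $M^{-1}$ is the compression of $G_J$ to $J \setminus I$. Let $P$ project onto the sites to the left of $I$. (If $I$ is empty, take $M = H_J - E$ and project onto the sites $n \le x$.) Only one entry of $M$ and its transpose connect the ranges of $P$ and $P^\perp$. By Cramer's rule, this entry has modulus $|\det(H_I - E)|^{-1}$. Now $G_J(x,y)$ is an entry of $[P,M^{-1}] = M^{-1}[M,P]M^{-1}$, which proves the bound.
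\end{proof}

We return to $\Z^d$. All parameters will be functions of one large integer $\ell$:
\begin{equation}\label{e.param}
\begin{gathered}
a = \ell^{-1/4}, \qquad \nu = 2d+2, \qquad L_0 = \ell^2, \qquad L_{k+1} = L_k^\nu, \\
\theta = L_1^{-4d}, \qquad \eta = \theta^3, \qquad \tau_k = \exp \big( -L_{k-1}^{1/4} \big) \quad (k \ge 1).
\end{gathered}
\end{equation}
From now on, $\ell$ is assumed to be large in terms of $d$ and the other fixed data. Note that $\theta$ and $\eta$ are fixed powers of $\ell$. On the other hand, for each fixed $s$ and large $\ell$, we have $\tau_k \le L_k^{-s}$ for all $k \ge 1$.

A separable potential $U(n) = \sum_i U_i(n_i)$ on $\Lambda_{3L_1}$ is called \emph{good} if the following two conditions hold for every $E \in \R$.
\begin{enumerate}
\item[(G1)] For each $U_i$ and each interval $J \subset [-3L_1,3L_1]$ with $\ell - 2$ points, $\beta(J,E) \ge \ell^{2/5}$.
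\item[(G2)] At most $\ell^{3d/2}$ sites $y \in \Lambda_{2L_1}$ satisfy $\dist \big( E, \sigma(H^U_{\Lambda_{\ell-1}(y)}) \big) \le \theta$.
\end{enumerate}

\begin{prop}\label{p.good}
Let $U_i = v_i + \xi_i$ on $[-3L_1,3L_1]$, where the $v_i$ are fixed, $|v_i| \le B$, and all the $\xi_i(t)$ are independent and uniform on $[-a,a]$. If $\ell \ge \ell_0(d,B)$, then $U$ is good with probability at least $1 - \exp(-\ell^{1/3})$.
\end{prop}

\begin{proof}
By Lemma~\ref{l.barrier}, (G1) fails with probability at most $C L_1 \ell \, e^{-c_0 \sqrt{\ell}/2}$.

Put $s = \lfloor \sqrt{\ell}/2 \rfloor$, and suppose that (G2) fails at $E$. Since $(2\ell s)^d \le \ell^{3d/2}$, there is an $i$ such that the $i$-th coordinates of the sites counted in (G2) cannot be covered by $s$ intervals with $2\ell$ points each. Hence there are $s$ such sites whose cubes have pairwise disjoint projections $J_1, \ldots, J_s$ to the $i$-th axis. Each of these cubes has an eigenvalue within $2\theta$ of the same point $E'$ of a fixed net with $C/\theta$ points.

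Fix $i$, $E'$ and the sites, and condition on all $U_{i'}$ with $i' \ne i$. The spectrum of the $j$-th cube is the sum of $\sigma(H^{U_i}_{J_j})$ and a fixed set with at most $(2\ell)^{d-1}$ elements. So the $s$ events are independent, and by \eqref{e.wegner} each has probability at most $2(2\ell)^d \theta/a$. Thus (G2) fails with probability at most
$$
\frac{Cd}{\theta} \Big( (4L_1+1)^d \, \frac{2 (2\ell)^d \theta}{a} \Big)^s \le Cd \, \theta^{s/2 - 1}.
$$
The sum of the two bounds is less than $\exp(-\ell^{1/3})$.
\end{proof}

\section{From Local Separability to Localization}\label{s.msa}

In this section $V$ is a fixed bounded potential on $\Z^d$, and solutions are real-valued. If $Hu = Eu$ on a cube $\Lambda$ and $E \notin \sigma(H_\Lambda)$, then
\begin{equation}\label{e.poisson}
u(y) = - \sum G_\Lambda(y,z) u(z'), \qquad y \in \Lambda,
\end{equation}
where the sum is over the lattice edges $(z,z')$ with $z \in \Lambda$ and $z' \notin \Lambda$.

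A site $y$ is \emph{$(L,q)$-regular} at $E$ if every $u$ with $Hu = Eu$ on $\Lambda_{L-1}(y)$ satisfies $|u(y)| \le q \max_{\Lambda_L(y)} |u|$. By iteration,
\begin{equation}\label{e.iterate}
\text{if all sites of $\Lambda_{jL}(y)$ are $(L,q)$-regular, then $y$ is $(jL,q^j)$-regular.}
\end{equation}
Put $m_0 = 1/\ell$ and $m_{k+1} = m_k - 3L_k^{-3/4}$, so that $m_k \ge m_0/2$ for all $k$. We use four notions, of which the last two do not depend on the energy.
\begin{itemize}
\item $y$ is \emph{$k$-singular} at $E$ if it is not $(L_k, e^{-m_k L_k})$-regular.
\item $y$ is \emph{$k$-resonant} at $E$, for $k \ge 1$, if $\dist(E,\sigma(H_{\Lambda_r(y)})) \le \tau_k$ for some integer $0 \le r < L_k$.
\item $x$ is \emph{$k$-sparse} if, for every $E$, the cube $\Lambda_{L_{k+1}}(x)$ contains at most $L_k^{2d}$ sites that are $k$-singular.
\item $x$ is \emph{$k$-separated}, for $k \ge 1$, if any two disjoint cubes in $\Lambda_{2L_{k+2}}(x)$ have spectra more than $2\tau_k$ apart.
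\end{itemize}
If $x$ is $k$-separated, then for each $E$ the $k$-resonant sites in $\Lambda_{L_{k+2}}(x)$ form a set of diameter less than $2L_k$.

\begin{lemma}\label{l.start}
If there is a good $U$ with $|V(x+n) - U(n)| \le \eta$ for all $n \in \Lambda_{3L_1}$, then $x$ is $0$-sparse.
\end{lemma}

\begin{proof}
Take $x = 0$ and fix $E$. Let $y \in \Lambda_{2L_1}$ be a site that is not counted in (G2), and put $\Lambda = \Lambda_{\ell-1}(y)$. Consider $z \in \Lambda$ with $|z_i - y_i| = \ell - 1$. Let $J$ be the projection of $\Lambda$ to the $i$-th axis. Expand in orthonormal eigenvectors $\Phi_j$, with eigenvalues $\lambda_j$, of the operator in the remaining variables, which we denote by primes. This gives
$$
G^U_\Lambda(y,z) = \sum_j \Phi_j(y') \Phi_j(z') \, \big( H^{U_i}_J - (E - \lambda_j) \big)^{-1}(y_i,z_i).
$$
Each resolvent on the right has norm at most $\theta^{-1}$. By Lemma~\ref{l.green}, (G1) and Cauchy-Schwarz, $|G^U_\Lambda(y,z)| \le \theta^{-2} \exp(-\ell^{2/5}) \le \theta$. Also, $\|G^V_\Lambda - G^U_\Lambda\| \le 2\eta\theta^{-2} = 2\theta$. By \eqref{e.poisson}, $y$ is $(\ell,e^{-1})$-regular for $V$.

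By \eqref{e.iterate} with $j = \ell$, every $0$-singular site of $\Lambda_{L_1}$ is therefore within $L_0$ of a site counted in (G2). There are at most $\ell^{3d/2}(2L_0+1)^d \le L_0^{2d}$ of them.
\end{proof}

\begin{lemma}\label{l.step}
Let $k \ge 0$. If $y$ is $k$-sparse and is $(k+1)$-singular at $E$, then it is $(k+1)$-resonant at $E$.
\end{lemma}

\begin{proof}
Write $L = L_k$ and $L' = L_{k+1}$. Suppose that $y$ is $k$-sparse and not $(k+1)$-resonant. Let $Hu = Eu$ on $\Lambda_{L'-1}(y)$, and put $M_j = \max_{\Lambda_{jL}(y)} |u|$. Among the spheres $\{ |z-y| = jL \}$ with $1 \le j < L'/L$, at least
$$
L'/L - 1 - L^{2d} \ge (L'/L)(1 - 2/L)
$$
contain no $k$-singular site. On such a sphere, $|u| \le e^{-m_k L} M_{j+1}$. Applying \eqref{e.poisson} in $\Lambda_{jL-1}(y)$, we obtain
$$
M_j \le 2d (2L')^{d-1} \tau_{k+1}^{-1} e^{-m_k L} M_{j+1} \le e^{-m_k L + 2L^{1/4}} M_{j+1}.
$$
For the other $j$ we use $M_j \le M_{j+1}$. Since $(m_k - 2L^{-3/4})(1-2/L) \ge m_{k+1}$, it follows that $|u(y)| \le M_1 \le e^{-m_{k+1}L'} M_{L'/L}$. So $y$ is not $(k+1)$-singular.
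\end{proof}

\begin{prop}\label{p.criterion}
Suppose that, for all sufficiently large $k$, the origin is $k$-separated and, at every energy, every $k$-singular site in $\Lambda_{L_{k+2}}$ is $k$-resonant. Then $H$ is completely localized.
\end{prop}

\begin{proof}
Fix $y$. For $x$ with $r = |x-y|$ large, choose $k$ with $20L_k \le r < 20L_{k+1}$. The cubes $\Lambda_{r/3}(x)$ and $\Lambda_{r/3}(y)$ lie in $\Lambda_{L_{k+2}}$ and are more than $2L_k$ apart. So for each $E$, one of them contains no $k$-singular site. By \eqref{e.iterate}, its center $z \in \{x,y\}$ satisfies
\begin{equation}\label{e.either}
|u(z)| \le e^{-m_0 r/7} \max_{\Lambda_{r/3}(z)} |u| \qquad \text{whenever } Hu = Eu.
\end{equation}

Let $u \ne 0$ be a polynomially bounded solution, and choose $y$ with $u(y) \ne 0$. For large $r$, \eqref{e.either} cannot hold with $z = y$. So it holds with $z = x$, and $u(x) = O(e^{-m_0|x|/8})$. By Schnol's theorem (see \cite[Section~7]{K08}), spectrally almost every energy admits a non-zero polynomially bounded solution. Hence $H$ has pure point spectrum, and its eigenfunctions decay at this rate.

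Now let $y$ be arbitrary, and let $\varphi$ run through a real orthonormal eigenbasis. For large $r$, \eqref{e.either} and Cauchy-Schwarz give
\begin{align*}
\sum_\varphi |\varphi(x)\varphi(y)| & \le e^{-m_0 r/7} \sum_\varphi \Big( \|\varphi\|_{\ell^2(\Lambda_{r/3}(x))} |\varphi(y)| + |\varphi(x)| \, \|\varphi\|_{\ell^2(\Lambda_{r/3}(y))} \Big) \\
& \le 2 (r+1)^{d/2} e^{-m_0 r/7}.
\end{align*}
The left-hand side bounds $|\langle \delta_x, e^{-itH}\delta_y \rangle|$ for every $t$.
\end{proof}

\section{Applications to Random Potentials}\label{s.random}

\begin{proof}[Proof of Theorem~\ref{t.main4}]
Let $\zeta_i(n)$ be standard Gaussians and let $\xi(n)$ be uniform on $[-1,1]$, where $1 \le i \le d$ and $n \in \Z^d$. All these variables are independent. Let $\Phi(t) = \sqrt{2/\pi} \int_0^t e^{-s^2/2} \, ds$. This function is $1$-Lipschitz, and it maps a standard Gaussian to a uniform variable on $[-1,1]$. With $R = \theta^{-8}$, define
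\begin{equation}\label{e.model}
V(n) = a \sum_{i=1}^d \Phi(X_i(n)) + \frac{\eta}{4} \xi(n), \qquad X_i(n) = (2R+1)^{-\frac{d-1}{2}} \sum_{z \in \Lambda_R, \; z_i = 0} \zeta_i(n+z).
\end{equation}
This potential is stationary, bounded by $(d+1)\ell^{-1/4}$, and has range of dependence at most $2R$. Since $R$ and $\eta$ are powers of $\ell$, it suffices to prove that $H^{V+W}$ is almost surely completely localized whenever $\ell \ge \ell_0(d)$ and $\|W\|_\infty \le \eta/4$.

For the potential $V + W$, put
$$
p_k = \sup_x \PP(x \text{ is not $k$-sparse}), \qquad w_k = \sup_x \PP(x \text{ is not $k$-separated}).
$$
These events are semi-algebraic conditions on finitely many values of the potential, and hence measurable. The potential contains noise of size $\eta/4$, so \eqref{e.pairs} gives $w_k \le \tau_k^{1/2}$.

Let us estimate $p_0$. The variables $X_i(te_i)$, with $1 \le i \le d$ and $t \in \Z$, are independent standard Gaussians. So Proposition~\ref{p.good} applies to
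$$
U(n) = a \sum_i \Phi(X_i(n_i e_i)).
$$
For $n \in \Lambda_{3L_1}$, the centered Gaussian $X_i(n) - X_i(n_i e_i)$ has variance at most $3dL_1/R \le \theta^7$. Its modulus exceeds $\eta/(2d)$ with probability at most $2\exp(-1/(8d^2\theta))$. If this happens for no $i$ and $n$, then $|V - U| \le 3\eta/4$ on $\Lambda_{3L_1}$. By stationarity of $V$ and Lemma~\ref{l.start}, we get $p_0 \le 2\exp(-\ell^{1/3})$.

Next, let $1 \le s \le 2\nu$. Suppose that $x$ is $(k+1)$-separated, and that $\Lambda_{L_{k+2}}(x)$ does not contain $s$ sites, pairwise more than $5L_{k+1}$ apart, that fail to be $k$-sparse. By Lemma~\ref{l.step}, at each energy the $(k+1)$-singular sites of $\Lambda_{L_{k+2}}(x)$ are covered by $s$ cubes of radius $5L_{k+1}$. Hence $x$ is $(k+1)$-sparse.

Whether $y$ is $k$-sparse depends only on the potential in $\Lambda_{2L_{k+1}}(y)$. For $k \ge 3$ we have $L_{k+1} > 2R$, so these events are independent for sites as above. Therefore
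$$
p_{k+1} \le w_{k+1} + \big( |\Lambda_{L_{k+2}}| \, p_k \big)^s,
$$
where we may take $s = 1$ for $k \le 2$ and $s = 2\nu$ for $k \ge 3$.

The first three steps show that $p_3$ is smaller than any fixed power of $1/\ell$. In particular, the bound $p_k \le L_{k+3}^{-2d}$ holds for $k = 3$. If it holds for some $k \ge 3$, then
$$
p_{k+1} \le \tau_{k+1}^{1/2} + \big( \tfrac12 L_{k+3}^{-d} \big)^{2\nu} \le L_{k+4}^{-2d}.
$$
So it holds for all $k \ge 3$, and $\sum_k ( w_{k+1} + |\Lambda_{L_{k+3}}| \, p_k ) < \infty$. By Borel-Cantelli, almost surely and for all large $k$, the origin is $(k+1)$-separated and all sites of $\Lambda_{L_{k+3}}$ are $k$-sparse. Lemma~\ref{l.step} and Proposition~\ref{p.criterion} complete the proof.
\end{proof}

\section{Applications to Quasi-Periodic Potentials}\label{s.qp}

In both constructions of this section,
$$
f = F + \sum_{k \ge 0} g_k, \qquad f_k = F + g_0 + \cdots + g_k,
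$$
with $F = 0$ in the first one. The term $g_0$ provides local separability, and $g_k$ controls the resonances at scale $L_k$. With $a_k = \tau_k^{1/2}$ and a constant $C$ independent of $\ell$ and $k$, we will have $\|g_0\|_\infty \le Ca$ and $\|g_k\|_\infty \le Ca_k$ for $k \ge 1$. For large $\ell$, this implies
\begin{equation}\label{e.tails}
\|f - F\|_\infty < \varepsilon, \qquad \|f - f_0\|_\infty \le \eta/2, \qquad \|f - f_k\|_\infty \le \tau_k/2 \quad (k \ge 1).
\end{equation}

\subsection{Diophantine Frequencies}

\begin{proof}[Proof of Theorem~\ref{t.main2}]
We use the maximum metric on tori, and constants may depend on $\alpha$. Fix a smooth $\phi : \R \to [0,1]$ that is supported in $(-1,2)$ and equals $1$ on $[0,1]$.

We need a quantitative form of Kronecker's theorem: for $\delta \in (0,\frac12)$, the points $(h \cdot \alpha_1, \ldots, h \cdot \alpha_d)$ with $h \in \Z^b$ and $|h| \le C\delta^{-d-\sigma}$ are $\delta$-dense in $\T^d$. Indeed, let $\psi$ be a standard bump function of integral one, supported in a given $\delta$-ball. Its average over the points with $h \in \{1, \ldots, N\}^b$ differs from $1$ by at most
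$$
\sum_{n \ne 0} \frac{|\hat\psi(n)|}{2N \dist(\alpha(n),0)} \le \frac{C \delta^{-d-\sigma}}{N}.
$$
So the average is positive once $N > C\delta^{-d-\sigma}$.

Put $q = 7L_1$. By the above, there are $h_1, \ldots, h_d \in \Z^b$ with $|h_i| \le \ell^C$ and $\dist(h_i \cdot \alpha_j, \delta_{ij}/q) \le \eta^2$. With independent $\xi_{i,j}$, uniform on $[-a,a]$ and extended $3q$-periodically in $j$, set
$$
u_i(t) = \sum_{j \in \Z} \xi_{i,j} \, \phi(3qt - j) \quad (t \in \T), \qquad g_0(\omega) = \sum_{i=1}^d u_i(h_i \cdot \omega).
$$
For $t \in \T^d$, consider the separable potential $U^t(n) = \sum_i u_i(t_i + n_i/q)$ on $\Lambda_{3L_1}$. Each $\xi_{i,j}$ affects at most one of the values $u_i(t_i + n_i/q)$, and each value contains some $\xi_{i,j}$ with coefficient one. After conditioning on the other variables, Proposition~\ref{p.good} applies. An $\eta^2$-net in $\T^d$ has at most $\ell^C$ points, so we can fix the $\xi_{i,j}$ such that $U^t$ is good for all $t$ in the net. For every $\omega$, there is such a $t$ with
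$$
|g_0(\omega + \alpha(n)) - U^t(n)| \le C q L_1 \eta^2 \le \eta/2 \qquad (n \in \Lambda_{3L_1}).
$$
By \eqref{e.tails} and Lemma~\ref{l.start}, every site will be $0$-sparse for every $V_\omega$.

For $k \ge 1$, choose an integer $Q_k \le L_k^C$ with $\dist(\alpha(n),0) \ge 3/Q_k$ for $0 < |n| \le 4L_{k+2}$. Take new independent variables $\xi_j$, uniform on $[-a_k,a_k]$ and extended $Q_k\Z^b$-periodically, and set
$$
g_k(\omega) = \sum_{j \in \Z^b} \xi_j \prod_{l=1}^b \phi(Q_k \omega_l - j_l).
$$
Since $\|g_k\|_{C^r} \le C_r a_k Q_k^r$, the function $f$ is smooth for every choice of these variables. Moreover, $f$ and all $f_k$ have Lipschitz constant at most $\ell^C$. Interpolation with $\|f\|_\infty \le C\ell^{-1/4}$ gives a $\gamma > 0$ such that $\|f\|_{C^\gamma} \to 0$ as $\ell \to \infty$.

Suppose that $f_{k-1}$ has been fixed. For each $\omega$, the potential generated by $f_k$ contains noise of size $a_k$ on $\Lambda_{2L_{k+2}}$. Put $s = 6b+6$. We choose $g_k$ such that this potential has two properties.
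\begin{enumerate}
\item[(a)] There are no $\omega$ and $E$ for which $s$ disjoint cubes in $\Lambda_{2L_{k+2}}$ all have an eigenvalue within $2\tau_k$ of $E$.
\item[(b)] The set of $\omega$ for which two disjoint cubes in $\Lambda_{2L_{k+2}}$ have spectra within $3\tau_k$ has measure at most $2^{-k}$.
\end{enumerate}
If (a) fails, then it fails with $4\tau_k$ in place of $2\tau_k$ at a point of a fixed net, of mesh $\tau_k^2$ in $\omega$ and $\tau_k$ in $E$. By \eqref{e.wegner} and independence, the probability of this is at most
$$
C \tau_k^{-2b-1} \big( (4L_{k+2}+1)^{2d+1} \, 4\tau_k/a_k \big)^s \le C \tau_k^{-2b-1+s/3} < \tfrac12 .
$$
By \eqref{e.pairs}, Fubini and Markov's inequality, (b) also fails with probability less than $\frac12$. So the choice is possible.

Now consider the potentials generated by $f$. By (a) and \eqref{e.tails}, any cube of radius $L_{k+1}$ contains at most $s(4L_k)^d \le L_k^{2d}$ sites that are $k$-resonant at a given energy. By induction and Lemma~\ref{l.step}, for every $k \ge 1$, all $k$-singular sites are $k$-resonant and all sites are $k$-sparse. By (b), \eqref{e.tails} and Borel-Cantelli, for almost every $\omega$ the origin is $k$-separated for all large $k$. Proposition~\ref{p.criterion} applies.
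\end{proof}

\subsection{Arbitrary Frequencies and General Dynamics}

Without information on return times, a union bound over the phases is not available. We replace it by a local selection procedure. Let $\Omega$ and $T$ be as in Theorem~\ref{t.main3}.

Call a closed set $Y \subset \Omega$ \emph{thin} if $\sup_\omega \# \{ n : T^n\omega \in Y \} < \infty$. The sets with thin boundary form a $T$-invariant algebra $\A$. A \emph{step function} is a function with finitely many values whose level sets belong to $\A$. The following is a version of the small boundary and marker lemmas of \cite{L95, Sz15}.

\begin{lemma}\label{l.marker}
{\rm (a)} $\Omega$ has finite partitions into sets of $\A$ of arbitrarily small diameter.

{\rm (b)} For every integer $R \ge 1$, there is $M \in \A$ such that, for every $\omega$, the set $M_\omega = \{ z : T^z\omega \in M \}$ meets every cube of radius $R$, and its points are more than $R$ apart.
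\end{lemma}

\begin{proof}
(a) Let $b = \dim \Omega$. Take distinct $n_0, \ldots, n_b \in \Z^d$ and a closed set $K$ whose translates $T^{n_j}K$ are disjoint. Since $\dim K \le b$, every continuous map $K \to \R^{b+1}$ is a uniform limit of maps that omit the origin \cite[Chapter~VI]{HW41}. By Tietze's theorem, the functions $h \in C(\Omega,\R)$ for which the $h \circ T^{n_j}$ have no common zero in $K$ thus form an open dense set. By freeness, for each tuple $(n_j)$ finitely many such $K$ cover $\Omega$. So by Baire's theorem, there is a dense set of $h$ whose zero set meets each orbit at most $b$ times. The corresponding sets $\{h > 0\}$ belong to $\A$ and form a basis of the topology. This proves (a).

(b) By (a), freeness and compactness, there is a partition $A_1, \ldots, A_t$ of $\Omega$ in $\A$ with $T^n A_i \cap A_i = \emptyset$ for $0 < |n| \le R$. Put $M^0 = \emptyset$ and $M^i = M^{i-1} \cup ( A_i \setminus \bigcup_{|n| \le R} T^n M^{i-1} )$. Then $M = M^t$ works.
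\end{proof}

Note that a cube of radius $2R$ contains at most $4^d$ points of $M_\omega$.

\begin{lemma}\label{l.select}
Let $R$ and $M$ be as in Lemma~\ref{l.marker}, and let $X$ be a probability space. Let $\mathcal P \subset \A$ be a finite partition of $\Omega$ such that $M_\omega \cap \Lambda_{2R}$ is a constant set $M_A$ on each $A \in \mathcal P$. Suppose that each of the events $B_A \subset X^{M_A}$ has probability less than $(6R)^{-d4^d}$. Then there is a step function $\xi : M \to X$ such that
$$
\big( \xi(T^z\omega) \big)_{z \in M_A} \notin B_A \quad \text{for all } A \in \mathcal P \text{ and } \omega \in A.
$$
\end{lemma}

\begin{proof}
Partition $M$ into sets $C_1, \ldots, C_t \in \A$ with $T^n C_i \cap C_i = \emptyset$ for $0 < |n| \le 4R$. We define $\xi$ on these sets in turn. For $\omega \in A$, let $p_i(\omega)$ be the probability of $B_A$ when the coordinates $z$ with $T^z\omega \in C_1 \cup \cdots \cup C_i$ are frozen at $\xi(T^z\omega)$ and the others remain random.

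Let $\omega' \in C_i$. The value $\xi(\omega')$ matters only for the points $\omega = T^{-z}\omega'$ with $z \in \Lambda_{2R}$. For each of them, $z$ is the only coordinate frozen in step $i$. By Fubini and Markov's inequality, the values that would give $p_i(\omega) > (6R)^d p_{i-1}(\omega)$ have probability at most $(6R)^{-d}$. Since $|\Lambda_{2R}| < (6R)^d$, some value avoids this for all these $\omega$.

The set of such values is determined by finitely many step functions of $\omega'$. These record which sets $A$ and $C_j$ contain $T^n\omega'$ for $|n| \le 4R$, and the values already assigned at those points. Making the same choice for the same data, we obtain a step function on $C_i$.

For each $\omega$, at most $4^d$ steps change $p_i(\omega)$. Hence $p_t(\omega) < 1$. Since all coordinates are frozen at the end, $p_t(\omega) = 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main3}]
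At stage $k$ we construct a step function $\tilde g_k$, as in Step~1 or Step~2, and then replace it by a continuous function $g_k$, as in Step~3.

\smallskip
\emph{Step 1: the function $\tilde g_0$.} Take $R = \eta^{-2}$, a corresponding set $M$, and the space $X$ of arrays $(x_{i,t})$, $1 \le i \le d$, $|t| \le 3R$, with independent entries uniform on $[-a,a]$. Put $\chi(z) = \min\{1, \max\{0, 2 - |z|/R\}\}$. A step function $\xi : M \to X$ defines a step function $\tilde g_0$ by
$$
\tilde g_0(T^n\omega) = \sum_{z \in M_\omega \cap \Lambda_{2R}(n)} \chi(z-n) \sum_{i=1}^d \xi(T^z\omega)_{i, n_i - z_i}.
$$
The right-hand side depends only on $T^n\omega$, and $\|\tilde g_0\|_\infty \le 4^d d a$.

Choose $\mathcal P$ as in Lemma~\ref{l.select}, so fine that for $|n| \le 3L_1$ the function $F \circ T^n$ oscillates by at most $\eta/4$ on each $A \in \mathcal P$. Pick $\omega_A \in A$. For $(x^z) \in X^{M_A}$, consider the separable potential
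$$
U(n) = F(T^n\omega_A) + \sum_{z \in M_A} \chi(z) \sum_{i=1}^d x^z_{i, n_i - z_i}, \qquad n \in \Lambda_{3L_1},
$$
and let $B_A$ be the event that $U$ is not good. The one-dimensional summands of $F(T^n\omega_A)$ can be chosen bounded by $2\|F\|_\infty$. Some $z \in M_A$ has $\chi(z) = 1$. Conditioning on the other arrays, Proposition~\ref{p.good} gives $\PP(B_A) \le \exp(-\ell^{1/3})$. Since $R$ is a power of $\ell$, Lemma~\ref{l.select} applies, and we take $\xi$ from it.

For $|n| \le 3L_1$, replacing the weights $\chi(z-n)$ by $\chi(z)$, $z \in M_\omega$, causes an error of at most $CL_1/R \le \eta/4$. So for every $\omega$, the potential generated by $F + \tilde g_0$ is within $\eta/2$ of a good potential on $\Lambda_{3L_1}$.

\smallskip
\emph{Step 2: the function $\tilde g_k$ for $k \ge 1$.} Suppose that the continuous function $f_{k-1}$ has been constructed. Take $R = 2L_{k+2}$, a corresponding set $M$, and $X = [-a_k,a_k]^{\Lambda_R}$ with the uniform measure. Put
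$$
\tilde g_k(T^n\omega) = \sum_{z \in M_\omega \cap \Lambda_R(n)} \xi(T^z\omega)_{n-z},
$$
so that $\|\tilde g_k\|_\infty \le 4^d a_k$. Choose $\mathcal P$ as in Lemma~\ref{l.select}, so fine that for $|n| \le R$ the function $f_{k-1} \circ T^n$ oscillates by at most $\tau_k/2$ on each $A$. Pick $\omega_A \in A$. The random potential
$$
f_{k-1}(T^n\omega_A) + \sum_{z \in M_A \cap \Lambda_R(n)} x^z_{n-z}
$$
contains noise of size $a_k$ on $\Lambda_R$. Let $B_A$ be the event that two disjoint cubes in $\Lambda_R$ have spectra within $4\tau_k$. By \eqref{e.pairs}, $\PP(B_A) \le \tau_k^{1/3}$, so we may take $\xi$ from Lemma~\ref{l.select}. Then, for the potential generated by $f_{k-1} + \tilde g_k$ and any $\omega$, disjoint cubes in $\Lambda_{2L_{k+2}}$ have spectra more than $3\tau_k$ apart.

\smallskip
\emph{Step 3: continuity.} The function $\tilde g_k$ is locally constant off a thin set $Y_k$. The set $Y_k' = \bigcup_{|n| \le 2L_{k+2}} T^{-n}Y_k$ is thin as well. Say that it meets each orbit at most $b_k$ times. Choose an integer $\kappa(k) > k$, larger than all earlier $\kappa(j)$, such that $b_k \le L_{\kappa(k)}^{1/2}$. Any $b_k + 1$ translates of $Y_k'$ by distinct lattice vectors have empty intersection. So by compactness, every sufficiently small open neighborhood $Z_k$ of $Y_k'$ satisfies
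\begin{equation}\label{e.defects}
\# \{ n \in \Lambda_{L_{\kappa(k)+3}} : T^n\omega \in Z_k \} \le b_k \quad \text{for all } \omega.
\end{equation}
Fix such a $Z_k$. By Tietze's theorem, there is a continuous $g_k$ with $\|g_k\|_\infty \le \|\tilde g_k\|_\infty$ that equals $\tilde g_k$ outside the open neighborhood $\bigcap_{|n| \le 2L_{k+2}} T^n Z_k$ of $Y_k$. If $\omega \notin Z_k$, then $g_k(T^n\omega) = \tilde g_k(T^n\omega)$ for all $|n| \le 2L_{k+2}$. This completes the construction of $f$.

\smallskip
\emph{Step 4: the singular sites.} Fix $\omega$ and consider $V_\omega(n) = f(T^n\omega)$. Call $n$ a \emph{$j$-defect} if $T^n\omega \in Z_j$. By Steps~1--3, \eqref{e.tails} and Lemma~\ref{l.start}, a site that is not a $0$-defect is $0$-sparse, and for $j \ge 1$ a site that is not a $j$-defect is $j$-separated. We claim that the following holds for all $k \ge 1$ and all $E$.
\begin{enumerate}
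\item[$(*_k)$] Every $k$-singular site is $k$-resonant, or lies within $2L_k$ of a $j$-defect for some $j$ with $j < k \le \kappa(j)$.
\end{enumerate}

Let $k \ge 0$, and assume $(*_k)$ if $k \ge 1$. Suppose that $\Lambda_{2L_{k+1}}(y)$ contains no $j$-defect with $j \le k < \kappa(j)$. By Lemma~\ref{l.step}, $(*_{k+1})$ will follow if we show that $y$ is $k$-sparse. Since $\kappa(k) > k$, the site $y$ is not a $k$-defect. This settles the case $k = 0$.

If $k \ge 1$, then $y$ is $k$-separated. So the $k$-resonant sites of $\Lambda_{L_{k+1}}(y)$ lie in one cube of radius $2L_k$. By $(*_k)$, any other $k$-singular site of $\Lambda_{L_{k+1}}(y)$ is within $2L_k$ of a $j$-defect with $j < k \le \kappa(j)$. This defect lies in $\Lambda_{2L_{k+1}}(y)$, which forces $\kappa(j) = k$. There is at most one such $j$, and by \eqref{e.defects} there are at most $L_k^{1/2}$ such defects. Hence $\Lambda_{L_{k+1}}(y)$ contains at most
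$$
(1 + L_k^{1/2})(4L_k+1)^d \le L_k^{2d}
$$
sites that are $k$-singular. This proves the claim.

\smallskip
\emph{Step 5: the exceptional set.} Put
\begin{equation}\label{e.exceptional}
\mathcal N = \limsup_{j \to \infty} \mathcal N_j, \qquad \mathcal N_j = \bigcup_{|n| \le 2L_{\kappa(j)+2}} T^{-n} Z_j .
\end{equation}
If $\mu$ is an invariant probability measure, integrating \eqref{e.defects} gives
$$
\mu(\mathcal N_j) \le L_{\kappa(j)}^{1/2} \, |\Lambda_{2L_{\kappa(j)+2}}| \, / \, |\Lambda_{L_{\kappa(j)+3}}|.
$$
This is summable, so $\mu(\mathcal N) = 0$.

Let $\omega \notin \mathcal N$ and let $k$ be large. Every $j$ with $\kappa(j) \ge k$ is then large, so $\omega \notin \mathcal N_j$, and $\Lambda_{2L_{k+2}}$ contains no $j$-defect. Taking $j = k$, we see that the origin is $k$-separated. By $(*_k)$, all $k$-singular sites of $\Lambda_{L_{k+2}}$ are $k$-resonant. Proposition~\ref{p.criterion} completes the proof.
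\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main1}]
The action $T^n\omega = \omega + \alpha(n)$ is free and preserves Lebesgue measure. So the first assertion is Theorem~\ref{t.main3} with $F = 0$.

Let $b = 1$. The finite unions of arcs and points form an invariant subalgebra of $\A$ for which Lemma~\ref{l.marker}(a) holds. We may carry out the construction in this subalgebra. Then $Y_j'$ is finite, and $Z_j$, which is chosen after $\kappa(j)$, may consist of arbitrarily short arcs about its points. Choose them so short that $\mathcal N_j$ is covered by arcs $I$ with $\sum |I|^{1/(j+1)} \le 2^{-j}$. By \eqref{e.exceptional}, $\mathcal N$ then has Hausdorff dimension zero.
\end{proof}

\end{document}
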